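\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\renewcommand{\subsection}[1]{\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fI}{\mathfrak I}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fS}{\mathfrak S}
\newcommand{\val}{\mathrm{val}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tr}{\mathrm{tr}}
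\newcommand{\vir}{\mathrm{vir}}

\begin{document}
\title[Frobenius structures beyond the monotone case]{$P$-adic Gamma classes and Frobenius structures\\ beyond the monotone case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a closed symplectic manifold whose holomorphic spheres have nonnegative Chern number, and its small quantum connection in all Novikov variables. We prove that the Frobenius structure given by the $p$-adic Gamma class is overconvergent in the anticanonical direction and bounded in all others. This contains the overconvergence conjecture of Bai, Pomerleano and Seidel, with the optimal radius, as well as its Calabi--Yau counterpart. We also prove their conjecture on Frobenius eigenvalues, and show that the assumption on Chern numbers cannot be dropped.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed connected symplectic manifold of dimension $2n$. Our standing assumption is:
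\begin{equation}\label{eq:nef}
\parbox{30em}{for some tame almost complex structure $J$, every $J$-holomorphic sphere has nonnegative Chern number.}
\end{equation}
This holds for semipositive manifolds \cite[Chapter 6]{ms}, in particular if $M$ is monotone, if $c_1=0$, or if $n\le 3$. It also holds for smooth projective varieties with nef anticanonical bundle. We use one monomial $q^A$ for each $A\in H_2(M;\bZ)/\mathrm{torsion}$ which is a sum of classes of $J$-holomorphic spheres. The small quantum connection consists of the operators
\begin{equation}\label{eq:connection}
\nabla_\alpha=\partial_\alpha+\alpha\ast_q,\qquad \partial_\alpha q^A=(\alpha\cdot A)q^A,\qquad \alpha\in H^2(M;\bZ).
\end{equation}

Fix a prime $p$, which may be $2$, and $\pi\in\bC_p$ with $\pi^{p-1}=-p$. Normalize $\val(p)=1$, and change variables to $t^A=\pi^{-c_1(A)}q^A$. Let $\mu$ act on $H=H^*(M;\bC_p)$ by $\lfloor\deg/2\rfloor$; we call its eigenvalues \emph{weights}. A Frobenius structure is a series $\sum_A\Phi_At^A$, with $\Phi_A\in\mathrm{End}(H)$ and $\Phi_0$ invertible, which carries the pullback of \eqref{eq:connection} under $t^A\mapsto t^{pA}$ to \eqref{eq:connection} itself. It is determined by its constant term. Throughout, $\Phi$ is the one with
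\begin{equation}
\Phi_0(x)=\Gamma_p(TM)\smile p^{-\mu}x,
\end{equation}
where $\Gamma_p(TM)$ is the multiplicative characteristic class of Morita's Gamma function.

For monotone $M$, specialize to one variable by $t^A=t^{c_1(A)}$. Bai, Pomerleano and Seidel conjectured that $\Phi$ then has radius of convergence $>1$, and that the Betti numbers give the valuations of its eigenvalues at $(p-1)$-st roots of unity \cite[Conjectures 1.2 and 1.5]{bps}. The closest earlier work is the following.
\begin{itemize}\itemsep.4em
\item The first conjecture is proved in \cite[Theorems 1.9 and 1.10]{bps} for toric Fano varieties and Grassmannians, and the second for Grassmannians at large primes. This builds on results of Dwork and Sperber for projective spaces \cite{dwork,sperber}. Computations in \cite[Appendix A]{bps} suggest that the radius is always at least $p^{(p-1)/p^2}$.
\item For Calabi--Yau threefolds, Bai, Lee and Pomerleano formulated a counterpart, whose content is that the Frobenius has bounded denominators \cite[Conjecture 1.7(1)]{blp}. This is tied to the integrality of instanton numbers \cite{ksv}. For certain mirror families, the constant term was computed in \cite{bv}.
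\end{itemize}
Our main result is one estimate which covers both situations and everything between them.

\begin{theorem}\label{th:main}
Assume \eqref{eq:nef}. For every prime $p$ and every $b<(p-1)/p^2$, there is a constant $C$ such that
\[
\val(\Phi_A)\ge b\,c_1(A)-C\quad\text{for all }A.
\]
\end{theorem}

Note that $C$ is independent of $A$, even though infinitely many classes can have the same Chern number.

\begin{corollary}
(i) For every closed monotone $M$, the series $\Phi$ converges for $|t|<p^{(p-1)/p^2}$. In particular, \cite[Conjecture 1.2]{bps} holds.

(ii) For every closed symplectic $M$ with $c_1=0$, of any dimension, the coefficients of $\Phi$ are bounded.
\end{corollary}

The case $f=1$ of the next result is \cite[Conjecture 1.5]{bps}.

\begin{theorem}\label{th:slopes}
Let $M$ be closed monotone, $p$ any prime, and $\theta^{p^f-1}=1$. On even cohomology, $\Phi(\theta)\Phi(\theta^p)\cdots\Phi(\theta^{p^{f-1}})$ has exactly $b_{2k}(M)$ eigenvalues of valuation $-fk$, for each $k$.
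\end{theorem}

Theorem \ref{th:main} is sharp in two respects.

\begin{prop}\label{th:sharp}
Let $p$ be any prime.

(i) For the Hirzebruch surface $F_1$, the estimate fails for every $b>(p-1)/p^2$.

(ii) There is a smooth projective toric variety of complex dimension $2p$, not satisfying \eqref{eq:nef}, for which it fails even with $b=0$.
\end{prop}

We do not know whether \eqref{eq:nef} can be dropped when $p$ is large compared to $n$.

The proof of Theorem \ref{th:main} does not use mirror symmetry. We deform the fundamental solution of \eqref{eq:connection} to its $K$-theoretic version $S$, whose coefficients are integral rational functions of a parameter $y$. Its poles at roots of unity are described in Sections \ref{sec:moduli}--\ref{sec:k}. For projective varieties, such a description is due to Givental and Tonita \cite{gt}, and we borrow their decomposition of symmetric curves. The limit $y\to1$ was studied for nef anticanonical bundles in \cite{mr}. We derive what is needed in the symplectic category, using the charts of Abouzaid, McLean and Smith \cite{ams1,ams2}. A telescoping argument takes the place of the quantum Riemann--Roch theorem \cite{cg,cai}.

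The arithmetic has two steps. Section \ref{sec:zero} treats classes of Chern number zero, using all $p$-power roots of unity at once. Section \ref{sec:over} adds the other classes, by cancelling the poles at $p$-th roots of unity and applying the maximum principle. The idea of obtaining Frobenius intertwiners from such cancellations is due to Smirnov and Koroteev--Smirnov \cite{smirnov,ks}, who worked with vertex functions of quiver varieties; the substitution $y\mapsto y^{p^2}$ appears in \cite{ks}. Theorem \ref{th:slopes} and Proposition \ref{th:sharp} are proved in Sections \ref{sec:slopes} and \ref{sec:examples}.

\section{Background on $p$-adic products\label{sec:functions}}
Fix an identification of complex and $p$-adic roots of unity, by embedding $\bar\bQ$ into $\bC_p$. For a meromorphic function of $y$, let $|\cdot|_\rho$ be the Gauss norm on $|y-1|=\rho$. We use the Volkenborn integral $\int_{\bZ_p}f(a)\,da=\lim_k p^{-k}\sum_{0\le a<p^k}f(a)$ \cite{robert}. The integrals of the monomials $a^k$ are the Bernoulli numbers, which have absolute value $\le p$. For $r$ a power of $p$,
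\begin{equation}\label{eq:coset}
\int_{j+r\bZ_p}f(a)\,da=r^{-1}\int_{\bZ_p}f(j+ra)\,da .
\end{equation}

Let $x_i$ be the Chern roots of $TM$. Given a function $f(x)$ and a step $h$, define
\begin{equation}\label{eq:delta}
\Delta[f;h]=\prod_i\delta(x_i),\qquad \delta(0)=1,\qquad \partial_x\log\delta=h^{-1}\!\int_{\bZ_p}\log f(x+ah)\,da .
\end{equation}
Thus $\delta$ is the solution of $\delta(x+h)=f(x)\delta(x)$. This makes sense formally if $f\in\bC_p[[x,z]]$ has constant term $1$ and $h$ is a nonzero multiple of $z$. Set
\[
\td(x)=\frac{x}{1-e^{-x}},\qquad e_a(x,y)=\frac{1-y^{-a}e^{-x}}{1-y^{-a}}=1+\frac{1-e^{-x}}{y^a-1}.
\]
For a root of unity $\lambda$ of order $r$, put $y=\lambda e^z$ and
\begin{equation}
\Delta_\lambda(z)=\Delta\big[\td/(e_1\cdots e_{r-1});\,rz\big].
\end{equation}

We need two analytic versions, both variants of Koblitz's deformation of $\Gamma_p$ \cite{koblitz}. Let $\kappa=(-1)^p(p-1)!$, which is $1$ modulo $p$, and
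\begin{equation}\label{eq:epsilon}
\varepsilon(y)=1+\tfrac{\kappa-1}{p}(1+y+\cdots+y^{p-1})\in\bZ[y].
\end{equation}
This equals $\kappa$ at $y=1$, and $1$ at the other $p$-th roots of unity. From now on, $s=1-y$ and $h=\log y^p$.

\begin{lemma}\label{th:local-gamma}
The series $\Delta_1(z)$ converges for $0<|z|<|\pi|$. The class
\[
\tilde\Gamma(y)=\Delta\big[1/(\varepsilon e_1\cdots e_{p-1});\,h\big]
\]
is meromorphic on $|y-1|<|\pi|^{1/p}$, with poles only at $y^p=1$. At $y=1$, the operators $s^\mu\tilde\Gamma(y)s^{-\mu}$ and $s^\mu\Delta_1(h)s^{-\mu}$ are regular, with values $\Gamma_p(TM)$ and $1$.
\end{lemma}

\begin{proof}
The first claim holds because $\log\td(x)$ converges for $|x|<|\pi|$. On any closed subdisc of $|y-1|<|\pi|^{1/p}$ we have $|h|<|\pi|$, $|\varepsilon-1|<1$, and $|h/(y^j-1)|<1$ for $0<j<p$. Put $x=h\xi$. For both functions $f$ in question, $\log f$ is then a power series in $\xi$ whose coefficients are analytic in $y$ and decay geometrically. By \eqref{eq:delta}, the same is true of $G(\xi,y)=\log\delta(h\xi)$.

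For $f=\td$ we have $G(\xi,1)=0$. For the other function,
\[
G(\xi+1,1)-G(\xi,1)=-\log\Big(\kappa\prod_{0<j<p}(1+p\xi/j)\Big)=-\log\frac{\Gamma_p(p\xi+p)}{\Gamma_p(p\xi)},
\]
so $G(\xi,1)=-\log\Gamma_p(p\xi)$. Conjugation by $s^\mu$ replaces $x_i$ by $sx_i$, and $s/h\to-1/p$. It remains to recall that $\log\Gamma_p$ is odd.
\end{proof}

The second version lives on the whole open unit disc. Define $\Gamma(y)=\prod_i\gamma(x_i,y)$ by
\begin{equation}\label{eq:global-gamma}
\gamma(0,y)=1,\qquad \partial_x\log\gamma=-\frac1{\log y}\int_{\bZ_p^\times}\log e_a(x,y)\,da .
\end{equation}
There is no term linear in $x$ in $\log\gamma$. We write $\doteq$ for equality after deleting such linear terms, which contribute factors $\exp(\text{scalar}\cdot c_1)$.

\begin{lemma}\label{th:global-gamma}
$\Gamma$ is meromorphic on $|y-1|<1$, with poles only at $p$-power roots of unity, and $|\Gamma|_\rho$ stays bounded as $\rho\to1$. We have $\Gamma\doteq\tilde\Gamma$ where the latter is defined, and
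\begin{align}
\label{eq:gamma-lambda}
\Gamma(\lambda e^z)&\doteq\Delta_\lambda(z)\,\Delta_{\lambda^p}(pz)^{-1}\quad\text{for $\lambda\ne1$ of $p$-power order},\\
\label{eq:gamma-one}
\Gamma(e^z)&\doteq\Delta_1(z)\,\Gamma^{\mathrm{hom}}\,\Delta_1(pz)^{-1},
\end{align}
where $\Gamma^{\mathrm{hom}}$ is a power series in the $x_i/z$.
\end{lemma}

\begin{proof}
Each $x$-coefficient of $\log e_a$ is a polynomial in $(y^a-1)^{-1}$. Given $\rho<1$, let $r$ be the least power of $p$ with $|(y^r-1)/(y-1)|_\rho\le p^{-2}$. For $p\nmid j$, the $a^i$-coefficient of $(y^{j+ra}-1)/(y^j-1)$ is analytic on $|y-1|\le\rho$, of norm $\le p^{-i}$. By \eqref{eq:coset}, the function $(y-1)^k\int_{\bZ_p^\times}(y^a-1)^{-k}da$ is analytic there, of norm $\le pr$. On the other hand, minimality of $r$ gives $|\log y|_\rho=r|y^r-1|_\rho\ge rp^{-3}\rho$. This proves the first sentence.

The comparison with $\tilde\Gamma$ and \eqref{eq:gamma-lambda} follow from \eqref{eq:coset} and
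\[
e_{j+ra}(x,y)=e_j(x+a\log y^r,y)/e_j(a\log y^r,y),
\]
where $r$ is $p$, respectively the order of $\lambda$. For \eqref{eq:gamma-one}, write $e_a(x,e^z)=(1+x/az)\,\td(az)/\td(x+az)$, and integrate the logarithm of the last factor over $\bZ_p$ and over $p\bZ_p$.
\end{proof}

\section{Stable maps with an automorphism\label{sec:moduli}}

\subsection{Domains}
Choose a symplectic form with integral class which tames $J$, and call the area of a curve for that form its \emph{degree}. For $m\ge1$, let $\fM_m$ be the stack of nodal genus zero curves $C$ with marked points $x_0,x_\infty$, whose components are labelled by nonnegative degrees adding up to $m$. Components of degree zero must have at least three special points. Let $\cO(1)$ be the line bundle with these degrees, trivialized at $x_0$. Choosing a basis of its sections presents $\fM_m$ as $[U/GL_{m+1}]$, with $U$ a smooth variety. The stack $\fI_m$ of pairs $(C,g)$, where $g$ is an automorphism of finite order, is the disjoint union of the smooth stacks $[U^\gamma/Z(\gamma)]$, over conjugacy classes of matrices $\gamma$ of finite order.

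The \emph{spine} of $C$ is the chain of components joining $x_0$ to $x_\infty$. For $0<k<m$, the curves having a node of the spine with total degree $k$ on the $x_0$ side form a smooth divisor $\fD_k\cong\fM_k\times\fM_{m-k}$. Objects on the two factors will be denoted by $'$ and $''$. Let $L$ be the cotangent line at $x_0$. In the universal curve, let $Y_k$ be the divisor formed by the $x_\infty$ side of the curves in $\fD_k$. Then
\begin{equation}\label{eq:divisors}
\cO(x_\infty+Y_1+\cdots+Y_{m-1})\cong L\otimes\cO(x_0),
\end{equation}
since both sides have the same degree on each component and are trivial along $x_0$. Put
\begin{equation}
\phi_1=c_1(L),\qquad \phi_{k+1}=\phi_k-[\fD_k].
\end{equation}
Restricting \eqref{eq:divisors} to $x_\infty$ shows that $\phi_m$ is the Chern class of the tangent line there. Hence $(\phi_1,\dots,\phi_m)$ restricts on $\fD_k$ to $(\phi'_1,\dots,\phi'_k,\phi''_1,\dots,\phi''_{m-k})$.

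Let $\fI^\lambda_m\subset\fI_m$ be the open and closed part where $g$ acts by $\lambda$ on $L$, and trivially on every $\cO(\fD_k)$. It meets $\fD_k$ transversally in $\fI^\lambda_k\times\fI^\lambda_{m-k}$. In contrast, a component on which $g$ acts nontrivially on $\cO(\fD_k)$ lies entirely over $\fD_k$.

Suppose that $(C,g)\in\fI_m^\lambda$, with $\lambda$ of order $r$. The \emph{core} of $C$ is the largest connected subcurve containing the spine on which $g^r$ is the identity. The trees attached to the core are the \emph{legs}. Since $g^r$ acts nontrivially on the line smoothing the node between the core and a leg, this decomposition persists in families.

\subsection{Virtual classes}
We use the construction of \cite{ams1,ams2} (see also \cite{hs}), allowing the stack of domains to vary. Let $\fS=[U/G_{\bC}]$, where $U$ is a complex orbifold and $G$ a product of unitary groups, carry a family of marked and labelled genus zero curves with a finite order automorphism $g$. Let $X(\fS)$ be the space of points of $\fS$ together with a $g$-invariant $J$-holomorphic map $u:C\to M$ of the prescribed degrees. In all our cases, this is a compact orbispace.

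Choose a $G_{\bC}$-equivariant map $\chi:X(U)\to G_{\bC}/G\cong i\mathfrak g$, which amounts to choosing Hermitian metrics. Choose a unitary representation $V$ of $G$, with an equivariant linear map $\nu$ to $g$-invariant inhomogeneous terms supported away from the special points. We take $V$ so large that the equation $\bar\partial_Ju+\nu(e)=0$, for invariant $u$ and $e\in V$, has surjective linearization along $\chi^{-1}(0)$. Our analytic input is the gluing theorem \cite{ams1,ams2,swaminathan}: near $\chi^{-1}(0)$, the space $\cT$ of solutions is a fibrewise smooth topological submersion over $U$, whose vertical tangent bundle is the kernel of the linearization. (The case $g\ne1$ follows from $g=1$, by locally adding non-invariant terms and taking fixed points.)

Orient the fibres by deforming the linearization to a complex linear operator, and extend $\chi$ equivariantly to $\cT$. Then $X(\fS)$ is the zero set of the section $(e,\chi)$ over $\cT/G$. Its localized Euler class defines the virtual class $[X(\fS)]$, a functional on rational \v{C}ech cohomology.

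\begin{lemma}\label{th:virtual}
This class is independent of all choices, and its image under evaluation is invariant under deformations of $J$. Moreover:

(i) For a smooth divisor $\fS'\subset\fS$, capping $[X(\fS)]$ with the Thom class gives $[X(\fS')]$.

(ii) If $\fS'\to\fS$ is a proper quasi-finite map of smooth stacks, of Deligne--Mumford type and of degree $d\in\bQ$, then $[X(\fS')]$ pushes forward to $d[X(\fS)]$.

(iii) If the curves over $\fS'\times\fS''$ are obtained by joining two families at marked points, the virtual class is the product of the two classes, intersected with the diagonal of $M$.

(iv) The class depends only on the family of quotient curves $C/g$ over $\fS$.
\end{lemma}

\begin{proof}
Changing $\chi$ is a homotopy of the section. Two choices of $V$ are compared with their direct sum, in which each $\cT$ is the transverse zero set of the other component of $e$. Two presentations are compared with $U\times_{\fS}U'$; the pullback of a chart differs from the original by adding a vector bundle with its tautological section. A path of almost complex structures gives a cobordism.

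For (i) and (ii), pull back a chart, and use that $\cT$ is locally a product over $U$. For (iii), enlarge $V$ on both sides until evaluation is a fibrewise submersion; the fibre product over $M$ is then a chart for the joined curves. For (iv), use terms $\nu$ pulled back from $C/g$ and supported away from the branch points, which suffice by unique continuation. By removal of singularities, invariant solutions on $C$ are the same as solutions on $C/g$. The same holds for the linearized equation and for its deformation to a complex linear one, and the indices agree. So the two oriented charts coincide.
\end{proof}

Write $X_m=X(\fM_m)$, $IX_m=X(\fI_m)$ and $X^\lambda_m=X(\fI^\lambda_m)$. A subscript $A$ in place of $m$ denotes the part in homology class $A$. The quantum product with $\alpha\in H^2(M;\bZ)$ is
\begin{equation}\label{eq:product}
\alpha\ast_qx=\alpha\smile x+\sum_{A\neq0}(\alpha\cdot A)\,q^A\,\ev_{\infty*}([X_A]\cap\ev_0^*x);
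\end{equation}
see \cite{hirschi} for the divisor axiom and the comparison with the classical definition.

If $g$ acts on a virtual bundle $V$ with eigenbundles $V_\eta$, set $\ch_g(V)=\sum\eta\,\ch(V_\eta)$ and $\td_g(V)=\prod\td_\eta(V_\eta)$. Here $\td_\eta$ is the multiplicative class of the function $\td_1=\td$, respectively $\td_\eta(x)=(1-\eta^{-1}e^{-x})^{-1}$ for $\eta\ne1$. The virtual tangent bundle of $X_m$ is $T^{\vir}=R\Gamma(C,u^*TM)+T\fM_m$.

\begin{lemma}\label{th:kawasaki}
For any complex orbibundle $\xi$ on $X_A$, the number $\int_{[IX_A]}\ch_g(\xi)\,\td_g(T^{\vir})$ is an integer.
\end{lemma}

\begin{proof}
By \cite{ams1,ams2}, the chart for $\fM_m$ can be stabilized to a smooth almost complex orbifold with a complex obstruction bundle, the difference of tangent and obstruction bundles being $T^{\vir}$. The Koszul complex of the section, tensored with $\xi$, is a compactly supported $K$-theory class. Kawasaki's theorem \cite{kawasaki} expresses its index as an integral over the inertia orbifold. The integrand is $\ch_g(\xi)\td_g(T^{\vir})$ times the localized Euler class of the invariant part of the obstruction bundle. Finally, the fixed locus of $\gamma\in G$ in our chart is by definition a chart for $[U^\gamma/Z(\gamma)]$.
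\end{proof}

\subsection{The tangent bundle}
A connection on $TM$ makes each $u^*TM$ holomorphic. This defines a continuous map from $X_m$ to the stack of curves with a vector bundle, which is smooth over $\fM_m$. Indeed, after twisting by a high power of $\cO(1)$, the holomorphic sections form a vector bundle by linear gluing, and a frame gives a family of holomorphic maps to a Grassmannian. The index bundle is pulled back along this map. We can therefore prove identities between such bundles algebraically, and then pull them back.

Let $\Theta$ be the derived dual of the sheaf of differentials on $C$, with logarithmic poles allowed at the marked points and at the nodes of the spine. Deformation theory gives $T\fM_m=-R\Gamma(\Theta)+\sum_k(\cO(\fD_k)-1)$. Put $\mathcal N=u^*TM+\cO-\Theta$, and
\[
W=R\Gamma(C,\mathcal N),\qquad E_0=\ev_0^*TM,\qquad E_\infty=\ev_\infty^*TM,\qquad W^\circ=W-E_\infty .
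\]
Then
\begin{equation}\label{eq:tangent}
T^{\vir}-E_\infty=W^\circ-1+\sum_k(\cO(\fD_k)-1).
\end{equation}
At marked points and nodes of the spine, residues trivialize $\Theta$, so $\mathcal N$ restricts to $TM$. In particular, on $\fD_k$ the class $W^\circ$ is the sum of the corresponding classes for the two sides.

\subsection{Twisted sectors}
Dimensions are complex unless stated otherwise.

\begin{lemma}\label{th:dimension}
(i) The virtual dimension of $IX_A$ is everywhere $\le n-1+c_1(A)$. If $\lambda$ has order $r$, that of $X_A^\lambda$ is $\le n-1+c_1(A)/r$.

(ii) Consider the part of $IX_A$ of dimension $n-1+c_1(A)$ where $g\neq1$ acts trivially on $L$. On it, all integrals of powers of $\phi_1$ times classes pulled back by $(\ev_0,\ev_\infty)$ vanish.
\end{lemma}

\begin{proof}
(i) At a general point of $\fI_m$, no node can be smoothed equivariantly. Suppose that $C/g$ has $v$ components, and $b$ branch points which are not special points. Deforming $(C,g)$ means moving the special and branch points on $C/g$, so
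\[
\dim\fI_m=2(v-1)+2+b-3v=b-v.
\]
The stabilizer of a component of $C$ acts on it by rotations. It fixes two special points if the component is on the spine, and at least one otherwise. Hence $b\le v-1$. The Cauchy--Riemann operator contributes $n+c_1(C/g)$, where the last term is the Chern number of the induced map on $C/g$. By \eqref{eq:nef}, $c_1(C/g)\le c_1(A)$. On $X_A^\lambda$, all but finitely many orbits in $C$ have at least $r$ points, so $c_1(C/g)\le c_1(A)/r$.

(ii) Equality forces $b=v-1$. Hence the general spine is irreducible, we are in $X^1_A$, and there is a leg. Pass to the finite cover on which one leg is singled out. By the same count as before, the stack of domains for that leg has dimension $-1$, so its moduli space has dimension $\ge n-1$. The integrand comes from the rest of the curve. By Lemma \ref{th:virtual}(iii), it suffices to show that the virtual class of the leg has zero image under evaluation at the attaching point.

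For this we may perturb $J$ to be generic; by Gromov compactness, \eqref{eq:nef} survives in degrees $\le m$. Equality in (i) also forces every component on which $g$ is not the identity to have Chern number zero. The first component of the leg is rotated by $g$. If the map is constant there, then by stability that component carries a tree which is moved by $g$. In either case, the attaching point is mapped to a nonconstant sphere of Chern number zero. Such spheres of degree $\le m$ cover a compact set of real dimension $\le 2n-4$, so the image vanishes.
\end{proof}

\begin{lemma}\label{th:stems}
Let $\lambda$ have order $r$. Only classes of the form $rA$ occur in $X^\lambda_m$. There is a space mapping to $X^\lambda_{rA}$ and to $X^1_A$, compatibly with evaluation, with a homology class whose images are $[X^\lambda_{rA}]$ and $r^{-1}[X^1_A]$. On that space, with bars denoting objects from $X^1_A$,
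\begin{equation}\label{eq:stems}
\bar\phi_1=r\phi_1,\qquad W_\eta=\bar W_{\eta^r}\quad\text{if $\eta=1$ or $\eta^r\ne1$.}
\end{equation}
\end{lemma}

\begin{proof}
We may restrict to the open part of $\fI^\lambda_m$ where the degrees of the spine components are divisible by $r$. The group $\bZ/r$ acts on the core, freely away from the marked points and the nodes of the spine. So the legs form $l$ orbits of size $r$. Let $\fI^\#$ be the cover, of degree $r^l$, obtained by choosing one leg in each orbit. Attach the chosen legs to the quotient of the core, and equip the resulting curve $\bar C$ with $\bar g=g^r$. This defines a map $\fI^\#\to\fI^1_{m/r}$, and $C/g=\bar C/\bar g$.

To recover $(C,g)$, one needs the cyclic cover of the core of $\bar C$, and a preimage of each of the $l$ attaching points. The cover is classified by $r$-th roots of $\bar L$ and of the divisors $\bar\fD_k$; generically it is unique, with automorphism group $\bZ/r$. Our map is therefore proper and quasi-finite, of degree $r^{l-1}$. By Lemma \ref{th:virtual}(ii) and (iv), the class $r^{-l}[X(\fI^\#)]$ has the required images. Clearly $\bar L=L^r$.

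Cutting off the legs gives $W=W^{\mathrm{core}}+W^{\mathrm{legs}}$. The first term is defined like $W$ on the core, with logarithmic poles also at the attaching points. To the second, each leg contributes its virtual tangent space and the line smoothing its node, minus $TM$ at the node. The complex defining $W^{\mathrm{core}}$ is pulled back from the quotient. So $g^r$ acts trivially on $W^{\mathrm{core}}$, and its invariant part is $\bar W^{\mathrm{core}}$. The representation $W^{\mathrm{legs}}$ is induced from $\bar W^{\mathrm{legs}}$, so its $\eta$-eigenspace is $\bar W^{\mathrm{legs}}_{\eta^r}$ for every $\eta$. This proves \eqref{eq:stems}.
\end{proof}

\section{Splitting along the spine\label{sec:spine}}
Fix a root of unity $\lambda$, and introduce Novikov variables $Q^A$. For classes $\gamma_m$ on the spaces $X_m^\lambda$, define an $\mathrm{End}(H)$-valued series
\begin{equation}
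\langle\gamma_m\rangle_\lambda=\sum_{A\neq0}Q^A\,\ev_{\infty*}\big([X^\lambda_A]\cap\td_g(W^\circ)\,\gamma_m\,\ev_0^*(\cdot)\big),
\end{equation}
in which $m$ stands for the degree of $A$. Let $\iota_k$ be the inclusion of the part $X^\lambda_k\times_MX^\lambda_{m-k}$ of $X^\lambda_m$ lying over $\fD_k$. The Gysin map $\iota_{k*}$ is multiplication with the Thom class of $\fD_k$. By Lemma \ref{th:virtual}(i), (iii) and the additivity of $W^\circ$,
\begin{equation}\label{eq:splitting}
\Big\langle\sum_k\iota_{k*}(\gamma'_k\otimes\gamma''_{m-k})\Big\rangle_\lambda=\langle\gamma''_m\rangle_\lambda\,\langle\gamma'_m\rangle_\lambda .
\end{equation}
Set $X_0^\lambda=M$, with both evaluation maps the identity and $W=TM$.

\begin{definition}
Consider a sequence $\Omega$ of classes $\Omega_m(z)\in H^{\mathrm{even}}(X^\lambda_m)[[z]]$, $m\ge0$. On $X^\lambda_k\times_MX^\lambda_{m-k}$, form the divided difference
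\[
\partial_k\Omega=\frac{\Omega''_{m-k}(\phi_k)-\Omega''_{m-k}(\phi_{k+1})}{\phi_k-\phi_{k+1}} .
\]
We call $\Omega$ \emph{admissible} if, for every $m\ge1$,
\begin{equation}\label{eq:admissible}
\Omega_m(\phi_1)=(\ev_\infty^*\Omega_0)(\phi_m)+\sum_{0<k<m}\iota_{k*}\partial_k\Omega .
\end{equation}
\end{definition}

Expanding in the nilpotent class $\phi_1$, put
\begin{equation}
S^\Omega_\lambda(Q,z)=\Omega_0(z)+\Big\langle\frac{\Omega_m(z)}{z-\phi_1}\Big\rangle_\lambda,\qquad S_\lambda=S^1_\lambda .
\end{equation}
A series in $Q$ is \emph{regular} if its coefficients have no pole at $z=0$. We write $U\sim U'$ if $U'U^{-1}$ and its inverse are regular.

\begin{lemma}\label{th:admissible}
(i) Admissible sequences form a $\bC_p[[z]]$-algebra. A sequence is admissible if and only if all its homogeneous parts are, where $z$ has the degree of a Chern root.

(ii) If $\Omega$ is admissible, then $S_\lambda^\Omega S_\lambda^{-1}$ is regular. If also $\Omega_0$ is invertible, then $S^\Omega_\lambda\sim S_\lambda$.
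\end{lemma}

\begin{proof}
(i) Equation \eqref{eq:admissible} is linear and homogeneous, and holds for the constant sequences $1$ and $z$. It remains to treat products. For admissible $\Omega$, set $\omega_k=(\ev_\infty^*\Omega_0)(\phi_m)+\sum_{j\ge k}\iota_{j*}\partial_j\Omega$. Then $\iota_k^*\omega_{k+1}=\Omega''_{m-k}(\phi_{k+1})$, by \eqref{eq:admissible} on the second factor. Since $\iota_k^*\iota_{k*}$ is multiplication by $\phi_k-\phi_{k+1}$, we also get $\iota_k^*\omega_k=\Omega''_{m-k}(\phi_k)$. Given another admissible $\tilde\Omega$, the Leibniz rule for divided differences yields
\[
\iota_{k*}\partial_k(\Omega\tilde\Omega)=(\omega_k-\omega_{k+1})\tilde\omega_k+\omega_{k+1}(\tilde\omega_k-\tilde\omega_{k+1})=\omega_k\tilde\omega_k-\omega_{k+1}\tilde\omega_{k+1}.
\]
Summing over $k$ gives \eqref{eq:admissible} for the product.

(ii) Let $S^\vee=1-\langle(z-\phi_m)^{-1}\rangle_\lambda$. By \eqref{eq:splitting},
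\[
S^\Omega_\lambda S^\vee=\Omega_0+\Big\langle\frac{\Omega_m(z)}{z-\phi_1}-\frac{\ev_\infty^*\Omega_0(z)}{z-\phi_m}-\sum_k\iota_{k*}\frac{\Omega''_{m-k}(z)}{(z-\phi_k)(z-\phi_{k+1})}\Big\rangle_\lambda .
\]
The coefficient of $z^{-1}$ vanishes by \eqref{eq:admissible}. Applying this to all $z^j\Omega$ shows that $S_\lambda^\Omega S^\vee$ is regular. For $\Omega=1$, the bracket contains only negative powers of $z$, hence vanishes. So $S^\vee=S_\lambda^{-1}$.
\end{proof}

\begin{lemma}\label{th:examples}
The following sequences are admissible:

(i) $\Omega_0=\alpha z^j$ and $\Omega_m=\phi_m^j\,\ev_\infty^*\alpha$, for $\alpha\in H^{\mathrm{even}}(M)$;

(ii) $\Omega_0=1$ and $\Omega_m=\td(z-\phi_1)\prod_k\td(\phi_k-\phi_{k+1})$;

(iii) $\ch(W_\eta)-e^{-z}\,\ch((W-E_0)_{\eta\lambda})$, for any $\eta$;

(iv) $(\alpha\cdot A)z+\ev_0^*\alpha$, for $\alpha\in H^2(M;\bZ)$.
\end{lemma}

\begin{proof}
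For (i), and for the logarithm of (ii), equation \eqref{eq:admissible} is immediate. For (iii), let $Z_k=x_\infty+\sum_{j\ge k}Y_j$. In the $K$-theory of the universal curve,
\[
\cO-\cO(-Z_1)=\cO_{x_\infty}+\sum_k\cO_{Y_k}(-Z_{k+1}).
\]
Apply \eqref{eq:divisors} to the left side, and to the second factor of each $\fD_k$ on the right. Tensoring with $\mathcal N$ and pushing forward gives
\[
W-L^{-1}(W-E_0)=E_\infty+\sum_k\iota_{k!}\big((L'')^{-1}(W''-E_0'')\big).
\]
Take the Chern character of the $\eta$-eigenspace. By Riemann--Roch for a divisor, the $k$-th summand becomes
\[
\iota_{k*}\Big(\frac{e^{-\phi_{k+1}}-e^{-\phi_k}}{\phi_k-\phi_{k+1}}\,\ch((W''-E_0'')_{\eta\lambda})\Big),
\]
which is $\iota_{k*}\partial_k\Omega$. For (iv), replace $\mathcal N$ by the pullback of a line bundle with Chern class $\al$\(\alpha\), sum over $\eta$, and take the part of degree one.
\end{proof}

The same proofs work on the spaces $X_m$, with the factor $\td_g(W^\circ)$ omitted. The analogue of $S_\lambda$ is then
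\begin{equation}
\Pi(Q,z)=1+\sum_{A\neq0}Q^A\,\ev_{\infty*}\Big([X_A]\cap\frac{\ev_0^*(\cdot)}{z-\phi_1}\Big).
\end{equation}
By Lemma \ref{th:examples}(iv), $(z\partial_\alpha\Pi+\Pi\alpha)\Pi^{-1}$ is regular. It contains no positive powers of $z$, so it equals its constant term, which is \eqref{eq:product}. Thus $\Pi(q)=\Pi(q,-1)$ satisfies $\nabla_\alpha\Pi=\Pi\alpha$; it is Givental's fundamental solution.

From now on, an argument $cQ^r$ indicates the substitution $Q^A\mapsto c^{c_1(A)}Q^{rA}$. In this notation, $t^A\mapsto t^{pA}$ is $q\mapsto -q^p/p$, and
\begin{equation}\label{eq:phi}
\Phi=\Pi(q)\,\Gamma_p(TM)\,p^{-\mu}\,\Pi(-q^p/p)^{-1}.
\end{equation}

\section{The $K$-theoretic fundamental solution\label{sec:k}}
Define
\begin{equation}\label{eq:s}
S(Q,y)=1+\sum_{A\neq0}Q^A\,\ev_{\infty*}\Big([IX_A]\cap\frac{\td_g(T^{\vir}-E_\infty)}{1-y^{-1}\ch_g(L)}\,\ev_0^*(\cdot)\Big).
\end{equation}
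Its coefficients are rational functions of $y$, with poles only at roots of unity.

\begin{lemma}\label{th:integral}
In a basis of the lattice $\ch\,K^*(M)$, the coefficients of $S^{\pm1}$ have entries in $\bZ[[y^{-1}]]$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{th:kawasaki} to $L^k\otimes(\ev_0,\ev_\infty)^*(\xi_0\boxtimes\xi_\infty)$. The pairing $\int_M\td(TM)\,\ch(\xi_0)\,\ch(\xi_\infty)$ is unimodular, by Poincar\'e duality in $K$-theory.
\end{proof}

We will use this as follows. If a rational function lies in $\bZ[[y^{-1}]]$, and a product of cyclotomic polynomials clears its poles, then the outcome lies in $\bZ[y]$.

\begin{lemma}\label{th:poles}
Let $\lambda$ have order $r$. Then $S(Q,\lambda e^z)\sim S_\lambda(Q,z)$. In the $Q^A$-coefficient of $S_\lambda^{\pm1}$, the part which raises weight by $d$ has a pole of order at most $c_1(A)/r+d$.
\end{lemma}

\begin{proof}
In \eqref{eq:s} with $y=\lambda e^z$, let $T(z)=\sum_jT_jz^j$ consist of the term $1$ and of all components where $g$ does not act on $L$ by $\lambda$. This is regular. Each remaining component either lies in $X^\lambda_m$, or has a smallest $k$ for which $g$ acts nontrivially on $\cO(\fD_k)$. The latter kind make up the fibre products of $X^\lambda_k$ with the components counted in $T$.

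On such a fibre product, $T^{\vir}-E_\infty$ is the sum of the corresponding classes for the two sides and of $\cO(\fD_k)$. That line contributes $(1-\lambda^{-1}e^{-\phi_k}\ch_g(L''))^{-1}$, which is the denominator in \eqref{eq:s} for the second factor, at $z=\phi_k$. Using Lemma \ref{th:virtual}(iii), equation \eqref{eq:tangent}, and $(1-e^{\phi_1-z})^{-1}=\td(z-\phi_1)/(z-\phi_1)$, we get
\[
S(Q,\lambda e^z)=\sum_jT_j\Big(z^j+\Big\langle\phi_m^j\,\frac{\td(z-\phi_1)\prod_k\td(\phi_k-\phi_{k+1})}{z-\phi_1}\Big\rangle_\lambda\Big).
\]
Each $Q$-coefficient of this sum converges $z$-adically. Lemmas \ref{th:admissible} and \ref{th:examples}(i), (ii) now prove the first claim.

By Lemma \ref{th:dimension}(i), the term $z^{-k-1}\phi_1^k$ in $S_\lambda$ raises weight by at least $k+1-c_1(A)/r$. This gives the bound, which is preserved by products and inverses.
\end{proof}

A term $Q^Az^k$, times an operator raising weight by $d$, will be said to have \emph{excess} $c_1(A)+k+d$. All terms of $\Pi(Q,z)$ have excess zero.

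\begin{lemma}\label{th:limit}
All terms of $S(Q,e^z)-\Pi(Q,z)$ have positive excess. Hence $s^\mu S(sq,y)s^{-\mu}$ is regular at $y=1$, with value $\Pi(q)$.
\end{lemma}

\begin{proof}
By Lemma \ref{th:dimension}(i), the excess is nonnegative. It can only vanish for components of dimension $n-1+c_1(A)$ where $g$ acts trivially on $L$, and only for the lowest part of the integrand, which is a locally constant multiple of $(z-\phi_1)^{-1}$. The components with $g=1$ give $\Pi$. The others give zero by the proof of Lemma \ref{th:dimension}(ii), since the constant depends only on the ranks of the eigenbundles, which are deformation invariant. For the last claim, note that $z/s\to-1$.
\end{proof}

Next, we compare different roots of unity. On $X^1_A$, the rank of $W^\circ_1$ is the virtual dimension plus $1-n$. Counting degrees therefore shows:
\begin{equation}\label{eq:scaling}
\parbox{30em}{$a^\mu S_1(Q,az)a^{-\mu}$ is obtained from $S_1(Q,z)$ by replacing $\td(x)$ with $\td(ax)/a$, and $\td_\eta(x)$ with $\td_\eta(ax)$ for $\eta\ne1$.}
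\end{equation}
Set $\Sigma(Q,z)=S(Q,e^z)\Delta_1(z)$.

\begin{prop}\label{th:comparison}
Let $\lambda$ have order $r$, and $y=\lambda e^z$. Take any $\varepsilon\in1+z\bC_p[[z]]$, and put $c=\varepsilon r/\prod_{0<j<r}(1-y^{-j})$. Then
\[
S(Q,y)\,\Delta_\lambda(z)\,\Delta[1/\varepsilon;rz]\;\sim\;r^\mu\,\Sigma(cQ^r,r^2z)\,r^{-\mu}.
\]
\end{prop}

\begin{proof}
The product of the $\td_\eta(x)$ over all $r$-th roots $\eta$ of $\bar\eta$ is $\td_{\bar\eta}(rx)$ if $\bar\eta\ne1$, and $\td(rx)/r$ if $\bar\eta=1$. We combine this with \eqref{eq:scaling} and Lemma \ref{th:stems}. The factor $r^{-1}$ in that lemma matches $rz-\bar\phi_1=r(z-\phi_1)$, and we obtain
\begin{equation}\label{eq:xi}
r^\mu S_1(cQ^r,r^2z)r^{-\mu}=1+\Big\langle\frac{c^{c_1(A)/r}\,\Xi}{z-\phi_1}\Big\rangle_\lambda,\qquad
\Xi=\prod_{0<j<r}\td_{\lambda^j}(W_1^\circ-W_{\lambda^j}).
\end{equation}

Write $\equiv$ for equality modulo admissible sequences. Lemma \ref{th:examples}(i), (iii) gives
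\[
\ch(E_\infty)\equiv0,\qquad \ch(W_{\lambda^j})\equiv e^{jz}\ch(W_1)\quad(0<j<r),\qquad (1-e^{rz})\,\ch(W_1)\equiv\ch(E_0).
\]
Hence
\[
\ch(W_1^\circ-W_{\lambda^j})\equiv\frac{1-e^{jz}}{1-e^{rz}}\,\ch(E_0).
\]
The degree zero part of an admissible sequence is independent of $m$, so the bundle on the left has rank zero. The degree $k$ part of $f(z)e^x$ is $f(z\partial_x)x^k/k!$. Taking linear combinations of homogeneous parts, we get $\log\Xi\equiv\ev_0^*\sum_iG(x_i)$, where
\[
G=\sum_{0<j<r}\frac{1-e^{jz\partial_x}}{1-e^{rz\partial_x}}\log\frac{\td_{\lambda^j}(x)}{\td_{\lambda^j}(0)} .
\]
This satisfies $G(x+rz)-G(x)=\log f$, with
\[
f=\prod_{0<j<r}\frac{1-\lambda^{-j}e^{-x}}{1-y^{-j}e^{-x}}=\frac{c\,\td(x)}{\varepsilon\,\td(rx)\,e_1\cdots e_{r-1}} .
\]
Therefore $\Xi\cdot\ev_0^*\Delta[1/f;rz]$ is admissible. Since $c=1+O(z)$, exponentiating a multiple of Lemma \ref{th:examples}(iv) shows that $c^{c_1(A)/r}\ev_0^*\Delta[c;rz]$ is admissible too. Apply Lemma \ref{th:admissible}(ii) to their product. With \eqref{eq:xi}, this gives
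\[
S_\lambda(Q,z)\,\Delta[f/c;rz]\sim r^\mu S_1(cQ^r,r^2z)r^{-\mu}.
\]
Multiply on the right by $\Delta[\td(rx);rz]=r^\mu\Delta_1(r^2z)r^{-\mu}$, and use Lemma \ref{th:poles} on both sides.
\end{proof}

\section{Chern number zero\label{sec:zero}}
In this section we set $Q^A=0$ whenever $c_1(A)>0$. By \eqref{eq:nef}, that is a ring homomorphism. By Lemma \ref{th:dimension}(i), $S$ and $\Pi$ become unipotent: they are the identity plus terms which raise weight. We write $U^{(d)}$ for the part of $U$ raising weight by $d$.

Equation \eqref{eq:admissible} for Lemma \ref{th:examples}(iv) now says that $\ev_0^*c_1=\ev_\infty^*c_1$. So cup product with $c_1$ commutes with $S$ and $\Pi$. For this section, we delete the linear terms from all $\log\Delta_\lambda$. Their coefficients are regular in $z$, so Proposition \ref{th:comparison} remains true, while \eqref{eq:gamma-lambda} and \eqref{eq:gamma-one} become equalities. Put
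\[
B(Q,z)=\Sigma(Q,z)\,\Pi(Q,z)^{-1}=\sum_{d,k}B^{(d)}_k(Q)\,z^k .
\]

\begin{lemma}\label{th:half}
$B^{(d)}_k=0$ unless $d+2k\ge0$.
\end{lemma}

\begin{proof}
Let $\cD=z\partial_z+[\mu,\cdot]$, which multiplies each term by its excess. Differentiating \eqref{eq:scaling} at $a=1$ gives $\cD S_1=\langle\zeta/(z-\phi_1)\rangle_1$. Here $\zeta$ is $-\mathrm{rank}(W^\circ_1)$ plus the sum over $\eta$ of the additive classes of $W^\circ_\eta$ defined by $x\partial_x\log\td_\eta(x)$.

By Lemma \ref{th:examples}, $z\,\ch(W^\circ_\eta)\equiv0$ for $\eta\ne1$, and $z\,\ch(W_1^\circ)\equiv-\frac{z}{e^z-1}\ch(E_0)$. In particular, $z\,\mathrm{rank}(W_1^\circ)\equiv-\ev_0^*c_1\equiv0$. Taking homogeneous parts as in the previous proof, we get $z\zeta\equiv-z\,\ev_0^*\sum_iG(x_i)$, where $G(x+z)-G(x)=x\partial_x\log\td(x)$. Up to admissible terms, the right side is $-z\,\ev_0^*\cD\log\Delta_1$. Thus $z\cD(S_1\Delta_1)=S_1^\Omega\Delta_1$ for an admissible $\Omega$. Since $\Sigma\sim S_1\Delta_1$ and $\cD\Pi=0$, it follows that
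\[
(\cD B)B^{-1}=(\cD\Sigma)\Sigma^{-1}
\]
has at most a simple pole.

By Lemmas \ref{th:local-gamma} and \ref{th:limit}, $B-1$ has positive excess. So every term of $(\cD B)B^{-1}$ has $k\ge-1$ and $d+k\ge1$, hence $d+2k\ge0$. Induction on the excess transfers this inequality to $B$.
\end{proof}

Consider
\begin{equation}
\cF(Q,y)=S(Q,y)\,\Gamma(y)\,S(Q^p,y^p)^{-1}.
\end{equation}

\begin{prop}\label{th:bounded}
Let $0<\rho_0<|\pi|$. The $Q$-coefficients of $B^{\pm1}$ converge and are uniformly bounded on $|z|=\rho_0$. Those of $\cF$ are uniformly bounded on the set of points of $|y-1|<1$ at distance $\ge\rho_0$ from all roots of unity.
\end{prop}

\begin{proof}
Let $\lambda$ range over the roots of unity of $p$-power order $r$. Call a series $\sum U_{A,k}Q^Az^k$, which may depend on $\lambda$, \emph{bounded} if $|U_{A,k}|\rho_0^k$ is bounded independently of $A$, $k$ and $\lambda$. Boundedness for all $\rho_0$ implies convergence. All pole orders below are at most $n$, so a single substitution $(Q,z)\mapsto(Q^p,pz)$ preserves boundedness.

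Put
\begin{equation}\label{eq:br}
B_{[r]}=r^\mu B(Q^r,r^2z)r^{-\mu}=\sum_{d,k}r^{d+2k}B^{(d)}_k(Q^r)z^k .
\end{equation}
By Lemma \ref{th:half}, if $B^{(d)}$ is bounded then so is $B^{(d)}_{[r]}$. Since $r^\mu\Pi(Q^r,r^2z)r^{-\mu}=\Pi(Q^r,rz)$, Proposition \ref{th:comparison} says that
\[
S(Q,\lambda e^z)\,\Delta_\lambda(z)=R_\lambda\,B_{[r]}\,\Pi(Q^r,rz),
\]
where $R_\lambda$ is regular and unipotent, and $R_1=1$. Lemma \ref{th:global-gamma} then gives
\begin{align*}
\cF(Q,\lambda e^z)\cdot(R_{\lambda^p}B_{[r/p]})(Q^p,pz)&=R_\lambda B_{[r]}\qquad(\lambda\neq1),\\
\cF(Q,e^z)\cdot B(Q^p,pz)&=B\,\Psi .
\end{align*}
Here $\Psi=\Pi(Q,z)\Gamma^{\mathrm{hom}}\Pi(Q^p,pz)^{-1}$ has excess zero, so $\Psi^{(d)}=\Psi_d(Q)z^{-d}$.

We show by induction on $d\ge1$ that $B^{(d)}$, $\Psi^{(d)}$, $R^{(d)}_\lambda$ and $\cF^{(d)}(Q,\lambda e^z)$ are bounded. Assuming this for smaller $d$, we have, up to bounded terms,
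\begin{align}
\label{eq:linear-lambda}
\cF^{(d)}(Q,\lambda e^z)&\approx\big(R_\lambda^{(d)}+B_{[r]}^{(d)}\big)(Q,z)-\big(R_{\lambda^p}^{(d)}+B_{[r/p]}^{(d)}\big)(Q^p,pz),\\
\label{eq:linear-one}
\cF^{(d)}(Q,e^z)&\approx\Psi_d(Q)z^{-d}+B^{(d)}(Q,z)-B^{(d)}(Q^p,pz).
\end{align}

\emph{Polar parts.} By Lemmas \ref{th:integral} and \ref{th:global-gamma}, there is a constant $C$ with $\limsup_{\rho\to1}|\cF_A|_\rho<C$ for every $A$. Given $A$, choose $\rho$ close to $1$, with no roots of unity on its circle. For any integer $N$, the sum of the residues of $y^N\cF_A^{(d)}\,dy/y$ inside that circle is then bounded independently of $A$.

Take $N$ prime to $p$, and insert \eqref{eq:linear-lambda} and \eqref{eq:linear-one}. The $R$ terms have no residues, and the $B$ terms depend only on the order $r$. The sum of $\lambda^N$ over the roots of order $r$ is $1$ for $r=1$, is $-1$ for $r=p$, and vanishes for $r\ge p^2$. The two copies of $B^{(d)}(Q^p,pz)$ cancel. By the ultrametric inequality, we conclude that
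\[
\Psi_d(Q)\frac{N^{d-1}}{(d-1)!}+\sum_{1\le k\le d/2}\Big(B^{(d)}_{-k}(Q)-p^{d-2k}B^{(d)}_{-k}(Q^p)\Big)\frac{N^{k-1}}{(k-1)!}
\]
is bounded. Using $d$ different values of $N$, each coefficient of this polynomial is bounded. Since $d/2<d$, one of those coefficients is $\Psi_d/(d-1)!$.

If $U(Q)-aU(Q^p)$ is bounded and $|a|\le1$, then iteration gives the same bound for all $U_A$ with $A\ne0$. This shows that the polar part of $B^{(d)}$ is bounded. By \eqref{eq:br}--\eqref{eq:linear-one}, so are the polar parts of $\cF^{(d)}$ at all $\lambda$.

\emph{Regular parts.} Subtract from $\cF^{(d)}_A$ its principal parts inside the circle chosen above, and apply the maximum principle. This gives the bound on $\cF^{(d)}$ claimed in the proposition. Distinct roots of unity have distance $\ge|\pi|$, so in particular $\cF^{(d)}(Q,\lambda e^z)$ is bounded.

Now \eqref{eq:linear-one} bounds the terms $(B^{(d)}_k(Q)-p^kB^{(d)}_k(Q^p))z^k$ for $k\ge0$, and the same iteration shows that $B^{(d)}$ is bounded. (Its $A=0$ coefficient comes from $\Delta_1$, for which see Lemma \ref{th:local-gamma}.) Finally, \eqref{eq:linear-lambda} bounds $R^{(d)}_\lambda(Q,z)-R^{(d)}_{\lambda^p}(Q^p,pz)$. On regular series, the substitution does not increase norms. Iterating down to $R_1=1$ therefore bounds $R_\lambda^{(d)}$, which completes the induction. The inverse of $B$ is bounded because $B$ is unipotent.
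\end{proof}

\section{Overconvergence\label{sec:over}}
We return to all classes $A$. A superscript $0$ denotes the specialization from Section \ref{sec:zero}. Put
\[
P(Q,y)=S(Q,y)\,S^0(Q,y)^{-1}.
\]

\begin{lemma}\label{th:p}
Let $\ell=c_1(A)$, and let $\mathrm{cyc}_r$ be the $r$-th cyclotomic polynomial. In a basis of $\ch\,K^*(M)$, the matrices
\[
(P^{\pm1})_A(y)\prod_{r\le\ell}\mathrm{cyc}_r(y)^{\lfloor\ell/r\rfloor+n}
\]
have entries in $\bZ[y]$.
\end{lemma}

\begin{proof}
At a root $\lambda$ of order $r$, Lemma \ref{th:poles} shows that $P$ equals $S_\lambda(S^0_\lambda)^{-1}$, up to invertible regular factors on both sides. That series and its inverse are $1$ plus terms whose Chern number is a positive multiple of $r$. Hence $(P^{\pm1})_A$ has no pole if $r>\ell$. Otherwise the order of the pole is at most $\ell/r+n$, again by Lemma \ref{th:poles}. Now use Lemma \ref{th:integral}.
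\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $\varepsilon$ from \eqref{eq:epsilon}, and $c(y)=\varepsilon p/\prod_{0<j<p}(1-y^{-j})$. On $|y-1|<|\pi|^{1/p}$, define
\begin{equation}
\cG(Q,y)=S(Q,y)\,\tilde\Gamma(y)\,\Delta_1(h)\,p^\mu\,\Delta_1(ph)^{-1}\,S(cQ^p,y^{p^2})^{-1}.
\end{equation}
Its coefficients can only have poles at $y^p=1$. By Proposition \ref{th:comparison}, there are none at primitive $p$-th roots of unity.

To deal with $y=1$, let $s'=1-y^{p^2}$. As $y\to1$,
\[
s'/s\longrightarrow p^2,\qquad cs^p/s'\longrightarrow\frac{\kappa}{p\,(-1)^{p-1}(p-1)!}=-\frac1p .
\]
By Lemmas \ref{th:local-gamma} and \ref{th:limit}, $s^\mu\cG(sq,y)s^{-\mu}$ is regular at $y=1$, hence has analytic coefficients on the whole disc. By \eqref{eq:phi}, its value at $y=1$ is
\begin{equation}\label{eq:value}
\Pi(q)\,\Gamma_p(TM)\,p^\mu\cdot p^{-2\mu}\,\Pi(-q^p/p)^{-1}p^{2\mu}=\Phi\,p^{2\mu}.
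\end{equation}

Fix $|\pi|<\rho<|\pi|^{1/p}$. We estimate the three factors in
\[
\cG(Q,y)=P(Q,y)\,\cG^0(Q,y)\,P(cQ^p,y^{p^2})^{-1}
\]
in the norm $|\cdot|_\rho$. Up to a factor $\exp(\text{scalar}\cdot c_1)$ independent of $Q$,
\[
\cG^0(Q,y)=\cF(Q,y)\,B(Q^p,h)\,p^\mu\,B(Q^p,ph)^{-1},
\]
because $\Pi^0(Q,h)\,p^\mu=p^\mu\,\Pi^0(Q,ph)$. Since $|h|_\rho=\rho^p<|\pi|$, Proposition \ref{th:bounded} bounds all coefficients of $\cG^0$ by one constant.

Set $\beta=(\rho^{p-1}|\pi|)^{-1/p}$. The norm of $\mathrm{cyc}_r(y)$ is $\rho$ for $r=1$, is $\rho^{p-1}$ for $r=p$, is $|p|$ for higher powers of $p$, and is $1$ otherwise. Since $\sum_{k\ge2}p^{-k}=1/(p(p-1))$, Lemma \ref{th:p} gives
\[
|s^\ell P_A(y)|_\rho\le C(\ell+1)^n\beta^\ell,\qquad \ell=c_1(A).
\]
The norm of $\mathrm{cyc}_r(y^{p^2})$ is $|p|\rho^p$ for $r=1$, is $|p|$ for the other powers of $p$, and is $1$ otherwise. Also $|cs^p|_\rho=|p|\rho$. Hence
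\[
|(cs^p)^\ell(P^{-1})_A(y^{p^2})|_\rho\le C(\ell+1)^n\beta^{p\ell},
\]
and this term multiplies $q^{pA}$. Altogether, the $q^A$-coefficient of $s^\mu\cG(sq,y)s^{-\mu}$ has norm at most $C(\ell+1)^{2n}\beta^\ell$.

By the maximum principle, the same bound holds for \eqref{eq:value}. Passing from $q$ to $t$, we get
\[
|\Phi_A|\le C(\ell+1)^{2n}(|\pi|\beta)^\ell .
\]
As $\rho\to|\pi|^{1/p}$, the number $|\pi|\beta$ tends to $p^{-(p-1)/p^2}$. This proves the theorem.
\end{proof}

\section{Frobenius eigenvalues\label{sec:slopes}}
Now let $M$ be monotone. We specialize to a single variable $Q$, $q$ or $t$, and restrict to even cohomology. Choose a basis of $\ch\,K^0(M)$ adapted to the degree filtration, so that its leading terms form a homogeneous basis, with weights $w_1\ge w_2\ge\cdots$. We write $S$ in the first basis, and $\Pi$ and $\Phi$ in the second. The change of basis is the identity plus terms raising weight, so Lemmas \ref{th:poles} and \ref{th:limit} hold for these matrices. Let $\mathcal H$ be the ring of series $\sum a_\ell q^\ell/\ell!$ with $a_\ell\in\bZ$.

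\begin{lemma}\label{th:minors}
Every $a\times a$ minor of $\Pi(q)$ formed from the first $a$ columns lies in $\mathcal H$.
\end{lemma}

\begin{proof}
The total weight of any $a$ rows is $w_1+\cdots+w_a-d$, for some $d\ge0$. By Lemma \ref{th:poles}, the $Q^\ell$-coefficient of any such minor of $S_\lambda$ has a pole of order at most $\ell/r$. By the Cauchy--Binet formula, the same holds at each $\lambda$ for the $Q^\ell$-coefficient $f(y)$ of the corresponding minor of $S$. Hence
\[
(1-y)(1-y^2)\cdots(1-y^\ell)f(y)\in\bZ[y].
\]
By Lemma \ref{th:limit}, the $q^\ell$-coefficient of the minor of $\Pi$ is the limit of $(1-y)^{\ell-d}f(y)$ at $y=1$. So the polynomial above is divisible by $(1-y)^d$, and the value of the quotient at $1$ is $\ell!$ times that coefficient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:slopes}]
Factor $\Pi=VU$, with $V$ lower triangular and $U$ upper unitriangular. The entries of $V$ are ratios of minors from Lemma \ref{th:minors}, whose denominators have constant term $1$. So $V^{\pm1}$ has entries in $\mathcal H$. Regard these matrices as functions of $t$. By \eqref{eq:phi},
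\begin{equation}\label{eq:triangular}
T(t)=V(t)^{-1}\Phi(t)V(t^p)=U(t)\Phi_0U(t^p)^{-1}
\end{equation}
is upper triangular, with constant diagonal entries $p^{-w_i}$.

Let $\mathrm{dig}(\ell)$ be the sum of the digits of $\ell$ in base $p$. Let $\mathcal R$ consist of the bounded series $\sum a_\ell t^\ell$ for which $a_\ell\to0$ as $\mathrm{dig}(\ell)\to\infty$. Digit sums are subadditive, so this is a Banach algebra for the supremum norm on coefficients. It is preserved by $t\mapsto t^p$, and contains the entries of $\Phi$ by Theorem \ref{th:main}. Its unit ball contains $\mathcal H$, because $\val(\pi^\ell/\ell!)=\mathrm{dig}(\ell)/(p-1)$. Hence $T$ has entries in $\mathcal R$.

All coefficients of $(t-\theta)^{-1}$ have absolute value $1$, so $t-\theta$ is not a unit in $\mathcal R$. No multiple of it can then have distance $<1$ from $1$. Consequently, the quotient seminorm on $\mathcal R/(t-\theta)$ restricts to the usual absolute value on constants. In that quotient, \eqref{eq:triangular} gives
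\[
\Phi(\theta)\Phi(\theta^p)\cdots\Phi(\theta^{p^{k-1}})=V(t)\,T(t)T(t^p)\cdots T(t^{p^{k-1}})\,V(t^{p^k})^{-1}.
\]
Take $a$-th exterior powers. The outer factors and their inverses have norm $\le1$. The middle is a product of uniformly bounded triangular matrices, whose largest diagonal entry is $p^{-(w_1+\cdots+w_a)}$. Each monomial in the product contains a bounded number of off-diagonal entries. So the norm of the left side lies between $p^{k(w_1+\cdots+w_a)}$ and a fixed multiple of that.

Let $k$ run through multiples of $f$. By the spectral radius formula, the product of the $a$ largest eigenvalues of $\Phi(\theta)\cdots\Phi(\theta^{p^{f-1}})$ has absolute value $p^{f(w_1+\cdots+w_a)}$. This holds for every $a$, which proves the theorem.
\end{proof}

\section{Examples\label{sec:examples}}
We prove Proposition \ref{th:sharp}. For degree reasons, $\tr(c_1\ast_q)=\sum w_Aq^A$ involves only classes with $c_1(A)=1$. Taking determinants in \eqref{eq:phi}, which does not require \eqref{eq:nef}, gives
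\begin{equation}\label{eq:det}
\det\Phi=\det\Phi_0\cdot\prod_A\exp\big({-w_A}\pi(t^A-t^{pA})\big).
\end{equation}
An estimate as in Theorem \ref{th:main} would be inherited by this series.

For $F_1$, the one-variable trace is $-q$ \cite[Example A.3]{bps}. So \eqref{eq:det} is a multiple of Dwork's series $\exp(\pi(t-t^p))$, whose radius of convergence is exactly $p^{(p-1)/p^2}$ \cite{robert}. This proves (i).

For (ii), take $M=\mathbb P(\cO(-1)^{\oplus(p+1)}\oplus\cO)\to\bC P^{p-1}$. Its toric divisors have classes $x$ ($p$ times), $v$ ($p+1$ times) and $v+x$. Let $q_1$ and $q_2$ correspond to the curves with $(x,v)=(1,-1)$ and $(0,1)$, which have Chern numbers $-1$ and $p+2$. We claim that the coefficient $w$ of $q^A=q_1^{p+1}q_2$ in $\tr(c_1\ast_q)$ has valuation $1-p$.

Granting that, keep only the powers of $t^A$ in \eqref{eq:det}. They come from the factor indexed by $A$, since $A$ spans an extremal ray of the cone generated by classes of Chern number one. That factor has radius of convergence $|w|^{-1}<1$, and (ii) follows.

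To prove the claim, we use the toric mirror theorem without positivity assumptions \cite{ccit,iritani}. Consider
\[
I=\sum_{d,e\ge0}q_1^dq_2^e\,\frac{\prod_{j\le0}(v+jz)^{p+1}}{\prod_{j\le e-d}(v+jz)^{p+1}\prod_{j=1}^d(x+jz)^p\prod_{j=1}^e(v+x+jz)} .
\]
Correct it to the form $1+\tau/z+O(z^{-2})$, by applying a series in $q$ whose coefficients are polynomials in $z$ and the operators $z\partial_\alpha+\alpha$. The theorem identifies the $D$-module generated by $I$ with the big quantum connection along $\tau(q)$. In particular, the quantum ring at $\tau(q)$ is the $q$-adic completion of
\begin{equation}\label{eq:batyrev}
\bQ[q_1,q_2,\hat x,\hat v]/(\hat x^p-q_1\hat v^{p+1},\ \hat v^{p+1}(\hat v+\hat x)-q_2),
\end{equation}
where $\hat\alpha=\alpha+\partial_\alpha\tau$.

The $q_1^d$-coefficient of $I$ begins with $a_dv^{p+1}z^{d-p-1}$, where $a_d=\pm(d-1)!/d^p$. Modulo $(q_1^{p+2},q_2^2)$, the only correction is to subtract $a_{p+1}q_1^{p+1}(z\partial_v+v)^{p+1}I$. This gives
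\[
\tau=a_pq_1^pv^{p+1}+a'q_1^{p+1}xv^{p+1}-a_{p+1}q_1^{p+1}q_2,\qquad a'\in\bQ .
\]
By flatness, the one-form $\gamma\mapsto\tr(\gamma\ast_{q,\tau})$ is closed. At $\tau=0$, its primitive has $q^A$-coefficient $w$. Along $\tau(q)$, that coefficient is the one of $\tr(\hat c_1)$, which is an integer because the completion of \eqref{eq:batyrev} is already defined and free over $\bZ[[q_1,q_2]]$. Terms quadratic in $\tau$ are divisible by $q_1^{2p}$ and do not contribute. Hence $w$ plus the $q^A$-coefficient of $\tr(\tau\ast_q)$ is an integer.

The last term of $\tau$ is $p$-integral. The middle one contributes nothing, since $xv^{p+1}$ is nilpotent for the quantum product at $q_1=0$. For the first term, we work modulo $q_1^2$. Expanding $(z\partial_v+v)^{p+1}I$ gives
\[
\hat v^{p+1}=v^{p+1}+a''q_1xv^{p+1}+(-1)^pq_1q_2,\qquad a''\in\bQ .
\]
In \eqref{eq:batyrev}, the ratio $\xi=\hat x/\hat v$ satisfies $\xi^p=q_1\hat v$ and $\xi^{p(p+2)}(1+\xi)=q_1^{p+2}q_2$. Summing $\xi^{p(p+1)}$ over the small roots, by the residue theorem, gives $\tr(\hat v^{p+1})=(-1)^pp(p+1)q_1q_2$. The cohomology has rank $p(p+2)$, so
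\[
\tr(v^{p+1}\ast_q)=(-1)^{p+1}p\,q_1q_2 .
\]
Therefore $w\equiv\pm pa_p$ modulo $\bZ_p$, and $\val(w)=1-p$ as claimed.

\end{document}
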